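\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sc}{\mathscr S}
\newcommand{\He}{\mathscr H}
\newcommand{\FS}{\mathfrak S}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\bi}{\mathbf i}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\operatorname{LL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\oeu}{\overline{\mathrm{eu}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
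\def\para{\refstepcounter{thm}\par\medskip\noindent\textbf{\thethm.} }
\def\remarks{\refstepcounter{thm}\par\medskip\noindent\textbf{Remarks \thethm.} }
\numberwithin{equation}{thm}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\title[Loewy lengths of Weyl modules and Martin's conjecture]
{On Loewy lengths of Weyl modules, and counterexamples to Martin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Martin's conjecture asserts that the indecomposable projective modules in a $p$-block of weight $w<p$ of a symmetric group have Loewy length $2w+1$. We show that, for every prime $p$ and every $w<p$, some block of weight $w$ has Loewy length at least $2^{\lfloor cw/\log p\rfloor}$, where $c>0$ is an absolute constant. Thus the conjecture fails for every sufficiently large prime, and the Loewy length of a block with abelian defect group is not bounded by any polynomial in the Loewy length of the group algebra of its defect group. We obtain similar exponential bounds for Iwahori--Hecke algebras, Ariki--Koike algebras, their Specht modules, and the Weyl modules of cyclotomic $q$-Schur algebras, in every positive characteristic.
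\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $F$ be a field. We write $\He_{n,r}$ for the Ariki--Koike algebra over $F$ with parameters $q,Q_1,\dots,Q_r$, and $\Sc_{n,r}$ for its cyclotomic $q$-Schur algebra \cite{DJM}. In \cite{Wa}, Wada restricted the Weyl modules $W(\la)$ of $\Sc_{n,r}$ to the quantum group $U_q(\mathfrak g)$ of a Levi subalgebra of type $A$. This gave their characters, and related their composition factors to those in type $A$. The present paper concerns the way in which the composition factors are put together. The first invariant here is the Loewy length $\LL(M)$, the length of the radical series of a module $M$.

In characteristic zero, Loewy lengths are small. Suppose that $q^2\neq1$ and that the $Q_i$ are powers of $q^2$. The basic algebra of a block of $\He_{n,r}$ of weight $w$ is then graded in degrees $0,\dots,2w$, and is semisimple in degree $0$ (see \cite{BK2}, \cite{HM}). Hence its Loewy length is at most $2w+1$.

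In characteristic $p>0$, the basic case is the group algebra of a symmetric group. A block of weight $w<p$ has the abelian defect group $(\ZZ/p\ZZ)^w$, and \emph{Martin's conjecture} states that all its indecomposable projective modules have Loewy length $2w+1$ (see \cite{T}). This is classical for $w\leq1$. It was proved for $w=2$ by Scopes \cite{Sc}, for $w=3$ by Tan \cite{T}, and for Rouquier blocks by Chuang and Tan \cite{CT}. Every block of weight $w$ is derived equivalent to a Rouquier block \cite{CR}. For a block $B$ of an arbitrary finite group with abelian defect group $D$, Eaton and Livesey \cite{EL} proved a sharp bound when $p=2$, which implies $\LL(B)<2\LL(FD)$, and they conjectured similar bounds for all primes.

On the other hand, Williamson \cite{Wi2} showed that the decomposition numbers in weight $w<p$ need not agree with those in characteristic zero; see \cite{Sp} and \cite{BT} for recent developments. These results concern composition multiplicities and torsion. To our knowledge, they have left Martin's conjecture open.

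We prove that there is an absolute constant $c>0$ such that, for every prime $p$ and every $w<p$, some $p$-block $B$ of weight $w$ of a symmetric group satisfies
\[
\tag{0.1}
\LL(B)\geq 2^{\lfloor cw/\log p\rfloor}.
\]
Hence Martin's conjecture fails for all large $p$, already in weights of order $\log p\,\log\log p$, and no polynomial in $\LL(FD)$ bounds $\LL(B)$ (Corollary \ref{cor Martin}). The inequality (0.1) holds for Iwahori--Hecke algebras whenever $w$ is less than the (finite) quantum characteristic. Up to a polynomial factor, it also holds for a single Specht module or Weyl module. In higher level, we find Weyl modules of $\Sc_{n,n}$ whose Loewy length is exponential in $n$ for fixed $p$, although they are semisimple over $U_q(\mathfrak g)$ (Theorem \ref{thm main}, Remarks \ref{rem final}).

First, in \S\ref{sec counter}, we attach to $p$ and an integer $k$ a graph $\Gamma$ with $O(k\log p)$ vertices, and a product of projective spaces indexed by these vertices. On its cohomology we define an operator $\theta$ which counts from $0$ to $2^k-1$ in binary. Next, in \S\ref{sec layout} and \S\ref{sec sheaf}, we realize this cohomology as a stalk of a parity sheaf on a space of representations of a quiver of type $A$, and $\theta$ as an endomorphism of the sheaf. The graph is designed so that the intersection forms at all non-dense orbits of the support vanish modulo $p$. The sheaf is therefore indecomposable, which forces $\theta$ into the radical, while $\theta^{2^k-1}\neq0$. Finally, in \S\ref{sec main}, we pass from quiver Hecke algebras to blocks and Weyl modules.

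The use of parity sheaves on quiver representations to study quiver Hecke algebras is due to Maksimau \cite{Mak} and Williamson \cite{Wi1}. The closest geometric precedent is McNamara's construction of non-perverse parity sheaves \cite{Mc}, which generalizes the singularity of Kashiwara and Saito \cite{KS}. As in his work, we resolve a slice by a vector bundle over a product of projective spaces and compute Euler classes. What we add is a realization of arbitrary subdivided graphs, which controls all strata at once, and the counter.

\section{Review on Hecke algebras and parity sheaves}

From now on, $F$ has characteristic $p>0$.

\para
Let $A$ be a finite dimensional $F$-algebra with radical $J$. For an $A$-module $M$, $\LL(M)$ is the least $j$ with $J^jM=0$. Thus $\LL(A)$ is the largest Loewy length of an indecomposable projective module. If $\ve\in A$ is an idempotent, the radical of $\ve A\ve$ is $\ve J\ve$. Hence, for the $\ve A\ve$-module $\ve M$,
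\begin{equation}\label{eq corner}
\LL(\ve M)\leq\LL(M).
\end{equation}

\para
We normalize $\He_{n,r}$ as in \cite{Wa}, so that $(T_i-q)(T_i+q^{-1})=0$ for $i\geq1$. We write $\He_n=\He_{n,1}$; for $q=1$ this is $F\FS_n$. The quantum characteristic $e$ is the least positive integer with $1+q^2+\dots+q^{2e-2}=0$, or $\infty$ if there is none. The algebra $\He_{n,r}$ is cellular for the dominance order on $r$-partitions, and its cell modules are the Specht modules $S^\la$. We take $\Sc_{n,r}$ with at least $n$ rows in each component. Then $S^\la$ is obtained from $W(\la)$ by an idempotent truncation \cite{DJM}, so that
\begin{equation}\label{eq Weyl}
\LL(W(\la))\geq\LL(S^\la).
\end{equation}

\para
\label{par KLR}
Let $e\geq3$, and consider the quiver with vertex set $\ZZ/e\ZZ$ (or $\ZZ$ if $e=\infty$) and arrows $i\to i+1$. Let $\alpha_i$ and $\Lambda_i$ be its simple roots and fundamental weights. For $\alpha=\sum n_i\alpha_i$ with $n_i\geq0$, put $|\alpha|=\sum n_i$. Let $R_\alpha$ be the graded quiver Hecke algebra over $F$, with the usual generators $e(\bi)$, $y_j$, $\psi_j$ (see \cite{BK1}). For $\Lambda=\sum l_i\Lambda_i$ of level $r=\sum l_i$, let $R^\Lambda_\alpha$ be its quotient by the relations $y_1^{l_{i_1}}e(\bi)=0$.

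By \cite{BK1}, a non-zero $R_\alpha^\Lambda$ is isomorphic to a block of $\He_{|\alpha|,r}$, where $q^{2i}$ occurs $l_i$ times among the parameters, provided that $q^2\neq1$ or $r=1$. The weight of this block is
\begin{equation}\label{eq weight}
(\Lambda,\alpha)-\tfrac12(\alpha,\alpha),
\end{equation}
which for $r=1$ is the usual $e$-weight \cite{F}. The idempotents $e(\bi)$ are fixed by the cellular anti-involution, and $\dim e(\bi)S^\la$ is the number of standard $\la$-tableaux with residue sequence $\bi$. If $\ve$ is a sum of distinct $e(\bi)$, cellularity gives
\begin{equation}\label{eq dim}
\dim\ve R^\Lambda_\alpha\ve=\sum_\la(\dim\ve S^\la)^2 .
\end{equation}
If $\alpha$ is supported on $\{1,\dots,e-1\}$, the algebras $R_\alpha$ and $R_\alpha^\Lambda$ are those of the linear quiver, and do not depend on $q$.

\para
Let $W=\bigoplus_{i\in\ZZ}W_i$ be a finite dimensional graded complex vector space, and $\alpha=\sum(\dim W_i)\alpha_i$. The group $G=\prod GL(W_i)$ acts on
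\[
\Rep=\bigoplus_i\Hom(W_i,W_{i+1})
\]
with finitely many orbits. Each stabilizer is an extension of a product of general linear groups by a unipotent group. So the theory of parity complexes \cite{JMW} applies to the $G$-equivariant derived category, with coefficients in $F$, of any $G$-stable open subset $O\subset\Rep$. We write $\End^\bullet$ for the graded endomorphism algebra in this category. We use the following facts from \cite[\S2]{JMW}.
\begin{itemize}
\item[(P1)] If $\pi:Z\to O$ is proper and equivariant, $Z$ is smooth, and the fibres have no odd cohomology, then $\pi_*\underline F_Z$ is a parity complex.
\item[(P2)] An indecomposable parity complex is determined up to shift by its support. Its restriction to a $G$-stable open set is indecomposable or zero.
\item[(P3)] For a parity complex $\CE$ on $\Rep$, the restriction map $\End^\bullet(\CE)\to\End^\bullet(\CE|_O)$ is surjective.
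\end{itemize}

For a sequence $\bi$ of content $\alpha$, let $X_\bi$ be the variety of pairs consisting of $\phi\in\Rep$ and a $\phi$-stable complete graded flag of type $\bi$ in $W$. Let $\CL$ be the direct sum over $\bi$ of the direct images on $\Rep$ of $\underline F_{X_\bi}[\dim X_\bi]$.

\begin{thm}[\cite{Mak}; see \cite{VV} for characteristic zero]\
\label{thm Mak}
\begin{enumerate}
\item There is an isomorphism of graded algebras $R_\alpha\cong\End^\bullet(\CL)$. The $e(\bi)$ correspond to the projections, and $y_je(\bi)$ corresponds, up to sign, to the first Chern class of the $j$-th subquotient of the flag.
\item $\CL$ is a parity complex, and every orbit closure is the support of an indecomposable summand of $\CL$.
\end{enumerate}
\end{thm}

We also need a weak form of the multiplicity formula of \cite[\S3]{JMW}.

\begin{lem}\label{lem Euler}
Let $f:Y\to N$ be a proper map of complex varieties with $Y$ smooth, and let $a\in N$ be a point with smooth connected fibre. If $f_*\underline F_Y$ has a non-zero summand supported at $a$, then the normal bundle of $f^{-1}(a)$ in $Y$ has non-zero Euler class in $H^*(f^{-1}(a);F)$.
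\end{lem}

\begin{proof}
Under the Thom isomorphism, the map from the costalk of $f_*\underline F_Y$ at $a$ to its stalk is multiplication by the Euler class. For a complex supported at $a$, the map from costalk to stalk is an isomorphism.
\end{proof}

\section{A binary counter in a cohomology ring}
\label{sec counter}

\para
\label{par H}
Let $\Gamma$ be a finite graph, with a positive integer $d_v$ for each vertex $v$. We also write $\Gamma$ for the vertex set. For $U\subset\Gamma$, put
\[
H_U=F[h_v\mid v\in U]/(h_v^{d_v}\mid v\in U),\qquad \omega_U=\prod_{v\in U}h_v^{d_v-1},\qquad H=H_\Gamma .
\]
In this section, $h_v$ has degree $1$. Let $\int_U:H\to H_{\Gamma\setminus U}\subset H$ take the coefficient of $\omega_U$. We define
\[
\eu_U=\prod_{\text{edges $uv$ meeting $U$}}(h_u+h_v)\in H,\qquad
\vartheta_U(f)=\eu_U\cdot\int_Uf\quad(f\in H).
\]
Let $\oeu_U\in H_U$ be obtained from $\eu_U$ by setting $h_v=0$ for all $v\notin U$.

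\para
\label{par graph}
Fix $k\geq1$. We construct a particular graph, together with an acyclic orientation. Write
\[
p=\sum_{j=0}^L\gamma_j2^{L-j}\qquad\text{with }\gamma_j\in\{1,2\}.
\]
Every positive integer has such an expansion, and $L\leq\log_2p$. Let $S$ be the directed multigraph with vertices $c_0,\dots,c_L,g_0,\dots,g_L$, having $\gamma_j$ arrows $c_j\to g_j$ for each $j$, and one arrow $c_{j-1}\to c_j$ and two arrows $g_{j-1}\to g_j$ for each $j\geq1$. There are exactly $p$ paths from $c_0$ to $g_L$, and some two of them have no arrow in common.

Take $k$ copies of $S$, and let $x_i$ be the vertex $c_0$ of the $i$-th copy. Add a vertex $x_{k+1}$, and for $1\leq i\leq k$ add an arrow from the vertex $g_L$ of the $i$-th copy to $x_{i+1}$. Call the result $\Gamma^0$. Let $\Gamma=\Gamma(p,k)$ be obtained from $\Gamma^0$ by replacing every arrow with a directed path of length six.

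Let $S_i\subset\Gamma$ be the set of vertices, other than $x_{i+1}$, on the paths from $x_i$ to $x_{i+1}$. Then $\Gamma=S_1\sqcup\dots\sqcup S_k\sqcup\{x_{k+1}\}$. Only one arrow leaves $S_i$. We denote it by $z_i\to x_{i+1}$ and call it a \emph{link}. An arrow lying on all the paths from $x_i$ to $x_{i+1}$ is one of their last six arrows. Hence
\begin{equation}\label{eq bridge}
\text{there are exactly $p$ paths from $x_i$ to the tail of any such arrow.}
\end{equation}
Let $\operatorname{in}(v)$ be the number of arrows with head $v$. We put
\[
d_{x_i}=\operatorname{in}(x_i)+2\quad(i\leq k),\qquad d_{x_{k+1}}=1,\qquad d_v=\operatorname{in}(v)+1\quad\text{otherwise}.
\]
Note that $d_v\leq5$ for all $v$.

For $U\subset S_i$ with $x_i\in U$, let $\rho_U\in H_U$ be the product of $h_u+h_v$ over the arrows $u\to v$ with $v\in U$, where $h_u$ is read as $0$ if $u\notin U$. Then $\deg\rho_U=\deg\omega_U-1$.

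\begin{lem}\label{lem paths}
For $v\in U$, we have $h_v\rho_U=N\omega_U$, where $N$ is the number of paths from $x_i$ to $v$ inside $U$.
\end{lem}

\begin{proof}
A term in the expansion of $\rho_U$ is specified by the set $P$ of arrows inside $U$ at which the tail is chosen. Its product with $h_v$ is $\omega_U$ if and only if, for every $u\in U$,
\[
\sharp\{\text{arrows of $P$ leaving $u$}\}-\sharp\{\text{arrows of $P$ entering $u$}\}=\delta_{u,x_i}-\delta_{u,v}.
\]
Since there are no oriented cycles, this says that $P$ is a path from $x_i$ to $v$. All other monomials of this degree vanish in $H_U$.
\end{proof}

\begin{prop}\label{prop counter}
Let $\Gamma=\Gamma(p,k)$.
\begin{enumerate}
\item We have $\oeu_U=0$ for every non-empty $U\subset\Gamma$.
\item Put $U_i=S_1\cup\dots\cup S_{i-1}$. The operator $\theta=h_{x_1}+\sum_{i=2}^k\vartheta_{U_i}$ on $H$ is not injective, and $\theta^{2^k-1}\neq0$.
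\end{enumerate}
\end{prop}

\begin{proof}
(i) First, suppose that $U\subset S_i$. Let $o$ be the number of arrows leaving $U$. We have $o\geq1$, since every vertex has a path to $x_{k+1}$. The difference $\deg\oeu_U-\deg\omega_U$ is $o-1$ if $x_i\in U$, and $o$ otherwise. So we may assume that $x_i\in U$ and $o=1$. Let $v$ be the tail of the arrow leaving $U$, so that $\oeu_U=h_v\rho_U$. This arrow lies on every path from $x_i$ to $x_{i+1}$. A path from $x_i$ to $v$ cannot use it, and so stays inside $U$. By Lemma \ref{lem paths} and \eqref{eq bridge}, we get $\oeu_U=p\,\omega_U=0$.

Now let $U$ be arbitrary. Since $h_{x_{k+1}}=0$, the claim is clear for $U=\{x_{k+1}\}$, and we may assume that $x_{k+1}\notin U$. In $\oeu_U$, expand the factors $h_{z_i}+h_{x_{i+1}}$ of the links with both ends in $U$, and consider one term. Take the least $i$ such that $U\cap S_i\neq\emptyset$ and the term does not choose $h_{x_{i+1}}$ from such a factor. It exists, since the greatest $i$ with $U\cap S_i\neq\emptyset$ has this property. If $z_i\in U$, the link leaving $S_i$ contributes $h_{z_i}$. If $x_i\in U$ and $i>1$, the link entering $S_i$ contributes $h_{x_i}$, by minimality. So the term is divisible by $\oeu_{U\cap S_i}=0$.

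(ii) Put $\rho_i=\rho_{S_i}$. By Lemma \ref{lem paths} and degree considerations,
\begin{equation}\label{eq digit}
h_{z_i}\rho_i=0,\qquad h_{x_i}\rho_i=\omega_{S_i},\qquad h_{x_i}\omega_{S_i}=0,\qquad\int_{S_i}\rho_i=0 .
\end{equation}
The first equation gives $\rho_i(h_{z_i}+h_{x_{i+1}})=\rho_ih_{x_{i+1}}$. By induction on $i$, it follows that
\[
\eu_{U_i}=\rho_1\cdots\rho_{i-1}\,h_{x_i}\qquad(2\leq i\leq k).
\]
For $m=\sum_{i=1}^km_i2^{i-1}$ with $m_i\in\{0,1\}$, put
\[
f_m=\prod_{i:\,m_i=0}\rho_i\ \prod_{i:\,m_i=1}\omega_{S_i}.
\]
This is a non-zero element of $H=\bigotimes_iH_{S_i}$. By \eqref{eq digit}, the $i$-th summand of $\theta$ kills $f_m$ unless $m_1=\dots=m_{i-1}=1$ and $m_i=0$, and in that case it sends $f_m$ to $f_{m+1}$. Hence $\theta f_m=f_{m+1}$ for $m<2^k-1$, and $\theta f_{2^k-1}=0$.
\end{proof}

The orientation of $\Gamma(p,k)$ will not be used again.

\section{Multisegments attached to graphs}
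\label{sec layout}

\para
Let $\Gamma$ be a bipartite graph without multiple edges or isolated vertices. We call its vertices white and black, and write an edge as $st$ with $s$ white. Suppose that each vertex $s$ is given a segment $[a_s,b_s]$, where $a_s\leq b_s$ are positive even integers and the $a_s$ are distinct. We write $s\prec t$ if $a_s<a_t\leq b_s<b_t$. In this case we put
\[
\square(s,t)=\{(i,j)\mid a_s\leq i<a_t,\ b_s\leq j<b_t\}.
\]
The \emph{corner} of $s$ is the point $(a_s,b_s)$ if $s$ is white, and $(a_s-1,b_s-1)$ if $s$ is black. We call the family of segments a \emph{layout} of $\Gamma$ if the following conditions hold.
\begin{itemize}
\item[(L1)] We have $s\prec t$ for every edge $st$.
\item[(L2)] If $s\prec t$ and $s,t$ are not adjacent, then some integer point of $\square(s,t)$ lies in the rectangle of no edge.
\item[(L3)] The corner of a vertex lies only in the rectangles of the edges at that vertex.
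\end{itemize}
Note that the corner of a vertex does lie in the rectangle of every edge at that vertex.

\begin{lem}\label{lem layout}
Let $\Delta$ be a bipartite graph without isolated vertices. Suppose that its vertices and edges are numbered together by $1,\dots,m$, so that the number of an edge differs from those of its ends by less than $K$. Let $\Gamma$ be obtained from $\Delta$ by replacing each edge with a path of length three. Then $\Gamma$ has a layout whose segments have length at most $C_K$ and lie in $[1,C_Km]$, where $C_K$ depends only on $K$.
\end{lem}

\begin{proof}
We identify vertices and edges of $\Delta$ with their numbers. An edge $\eta=uv$ of $\Delta$ is replaced by the edges $u\eta^\bullet$, $\eta^\circ\eta^\bullet$ and $\eta^\circ v$, where $\eta^\circ$ is white and $\eta^\bullet$ is black. Put $\delta=1/(8K)$. We first assign rational points $(a_s,b_s)$ as follows:
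\begin{align*}
u&\mapsto\big(u-K+\tfrac12,\ u+K\big),&
\eta^\bullet&\mapsto\big(\eta+\tfrac14,\ u+K+\delta(K+u-\eta)\big),\\
v&\mapsto\big(v+K+\tfrac34,\ v-K-\tfrac14\big),&
\eta^\circ&\mapsto\big(\eta,\ v-K-\tfrac12+\delta(K+v-\eta)\big).
\end{align*}
Afterwards we add $2K+2$ to every $b_s$, add $K$ to both coordinates, and multiply both by $16K$. This gives positive even integers, distinct $a_s$, and the stated bounds. Along each edge $st$ we have $a_s<a_t$ and $b_s<b_t$, and the addition of $2K+2$ ensures that $a_t\leq b_s$. This proves (L1).

We check (L2) and (L3) in the rational coordinates, where the corner of a black vertex $t$ is $(a_t-\delta/2,b_t-\delta/2)$. The \emph{star} of a vertex of $\Delta$ consists of that vertex and its neighbours in $\Gamma$. The stars partition $\Gamma$. The star of a white vertex $u$, with the rectangles of its edges, lies in the horizontal band of heights $[u+K,u+K+\frac14]$. For a black vertex $v$, the band is $[v-K-\frac12,v-K-\frac14]$. These bands are pairwise disjoint. The rectangle of each remaining edge $\eta^\circ\eta^\bullet$ lies in the vertical strip over $[\eta,\eta+\frac14)$. Among the leaves of one star, $b$ strictly decreases as $a$ increases.

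The corner of the centre of a star lies in the band of that star and in no strip. The corner of $\eta^\circ$ or $\eta^\bullet$ lies in the strip of $\eta$ and in the band of its own star. By the monotonicity just noted, it does not lie in the rectangle joining the centre to another leaf. This proves (L3).

Let $s\prec t$ be non-adjacent. By the same monotonicity, $s$ and $t$ belong to different stars. So $\square(s,t)$ contains a horizontal segment $[a_s,a_t)\times\{j\}$, with $j\in\frac18\ZZ$, outside all bands. The strips cover $[a_s,a_t)$ only if it equals some $[\eta,\eta+\frac14)$, and then $(s,t)=(\eta^\circ,\eta^\bullet)$ would be an edge. Hence this segment contains a point $(i,j)$, with $i\in\frac14\ZZ$, outside all strips. This proves (L2).
\end{proof}

\begin{cor}\label{cor layout}
There is an absolute constant $C_0$ such that $\Gamma(p,k)$ has a layout whose segments have length at most $C_0$ and lie in $[1,C_0k\log p]$.
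\end{cor}

\begin{proof}
Let $\Delta$ be obtained from $\Gamma^0$ by subdividing each arrow once. It is bipartite, and gives $\Gamma(p,k)$ as in Lemma \ref{lem layout}. The pairs $\{c_j,g_j\}$ in the successive copies of $S$, followed by $\{x_{k+1}\}$, divide $\Gamma^0$ into $k(L+1)+1$ layers. Each arrow stays in a layer or goes to the next one, and at most five arrows start in each layer. Number the vertices and edges of $\Delta$ layer by layer, placing the pieces of an arrow in the layer of its tail. Then Lemma \ref{lem layout} applies with an absolute constant $K$ and $m=O(k\log p)$.
\end{proof}

\section{An indecomposable parity sheaf}
\label{sec sheaf}

In this section, $\Gamma$ is any bipartite graph with a layout and with positive integers $d_s$. We use the notation of \ref{par H}.

\para
Take complex vector spaces $V_s$ of dimension $d_s$, and put
\begin{equation}\label{eq alpha}
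W_i=\bigoplus_{a_s\leq i\leq b_s}V_s,\qquad n_i=\dim W_i,\qquad\alpha=\sum_in_i\alpha_i,\qquad\Lambda=\sum_in_i\Lambda_i .
\end{equation}
Let $\phi^0\in\Rep$ map $V_s\subset W_i$ identically to $V_s\subset W_{i+1}$ if $i<b_s$, and to zero if $i=b_s$. As a representation, $\phi^0$ is $\bigoplus M_s\otimes V_s$, where $M_s$ is the indecomposable representation supported on $[a_s,b_s]$. For $s\prec t$, we regard $A_{ts}\in\Hom(V_s,V_t)$ as a map from $W_{b_s}$ to $W_{b_s+1}$. Put
\[
\Sigma=\Big\{\phi^0+\sum_{s\prec t}A_{ts}\Big\}\subset\Rep .
\]

The space $\Ext^1(M_s,M_t)$ is the cokernel of $(M_t)_{a_s}\to(M_t)_{b_s+1}$. Since the endpoints are even, it is one-dimensional if $s\prec t$, and zero otherwise. So the $A_{ts}$ represent $\Ext^1(\phi^0,\phi^0)$, which is the normal space to the orbit of $\phi^0$. Hence the action map $G\times\Sigma\to\Rep$ is smooth along $G\times\{\phi^0\}$. The cocharacter of $G$ acting on $V_s$ with weight $a_s$ contracts $\Sigma$ to $\phi^0$, so the action map is smooth everywhere. Its image $O=G\Sigma$ is open.

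For $i\leq j$, write $\phi_{ij}=\phi_j\cdots\phi_i:W_i\to W_{j+1}$, and let $Y_{ij}=\im\phi^0_{ij}$. This is the sum of the $V_s$ with $a_s\leq i$ and $j<b_s$. For $\phi\in\Sigma$, the map $\phi_{ij}$ is the identity on these $V_s$. Therefore
\begin{equation}\label{eq rank}
\rank\phi_{ij}=\dim Y_{ij}+\rank\bar\phi_{ij},\qquad\text{where }\bar\phi_{ij}:W_i\to W_{j+1}/Y_{ij}
\end{equation}
is the induced map. The component of $\bar\phi_{ij}$ from $V_s$ to $V_t$ is the sum of the products $A_{s_ms_{m-1}}\cdots A_{s_1s_0}$ over the chains $s=s_0\prec\dots\prec s_m=t$ with $m\geq1$ and $b_{s_{m-1}}\leq j$.

\para
No segment ends at the odd number $a_s-1$. So for $\phi\in\Sigma$, the map $\phi_{a_s-1}$ is injective, and $W_{a_s}=\im\phi_{a_s-1}\oplus V_s$. In particular, the cokernels of $\phi_{a_s-1}$ form an equivariant vector bundle of rank $d_s$ on $O$.

Consider tuples $(\phi,(K_s)_{s\in\Gamma})$ with $\phi\in O$ and $\im\phi_{a_s-1}\subset K_s\subset W_{a_s}$, such that the image $\bar K_s$ of $K_s$ in the cokernel is a hyperplane if $s$ is white, and a line if $s$ is black. Let $Z$ be the reduced variety of those tuples which satisfy
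\begin{itemize}
\item[(a)] $\rank\phi_{ij}\leq\dim Y_{ij}$ whenever $(i,j)$ lies in the rectangle of no edge;
\item[(b)] $\dim\phi_{a_s,b_s}(K_s)\leq\dim Y_{a_s,b_s}$ for every white $s$;
\item[(c)] $\dim\phi_{a_t,b_t-1}(K_t)\leq\dim Y_{a_t-1,b_t-1}+1$ for every black $t$.
\end{itemize}
These conditions are closed and $G$-invariant. So the projection $\pi:Z\to O$ is proper and equivariant.

For $U\subset\Gamma$, let $\PP_U$ be the product over $s\in U$ of the space of hyperplanes (for $s$ white) or lines (for $s$ black) $\bar K_s\subset V_s$. We identify $H^*(\PP_U;F)$ with $H_U$, so that the $h_s$ are the hyperplane classes. Let $\CN$ be the vector bundle on $\PP_\Gamma$ with fibre
\[
\bigoplus_{\text{edges }st}\Hom(V_s/\bar K_s,\bar K_t).
\]
The summand for $st$ is a line bundle with first Chern class $-(h_s+h_t)$.

\begin{lem}\label{lem slice}
The variety $\pi^{-1}(\Sigma)$ is the total space of $\CN$. In particular, $Z$ is smooth and irreducible.
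\end{lem}

\begin{proof}
Let $\phi\in\Sigma$. By \eqref{eq rank}, condition (a) says that $\bar\phi_{ij}=0$ at the points in question. Suppose that it holds, and that $A_{ts}\neq0$ for a non-adjacent pair $s\prec t$. Choose such a pair with $a_t-a_s$ minimal. A longer chain from $s$ to $t$ with non-zero product would consist of edges. This is impossible, since each edge increases from a white vertex to a black one. So $A_{ts}$ is a component of $\bar\phi_{ij}$ for every $(i,j)\in\square(s,t)$, contrary to (L2).

Conversely, suppose that $A_{ts}=0$ unless $st$ is an edge. Then
\begin{equation}\label{eq blocks}
\bar\phi_{ij}=\sum A_{ts},\quad\text{summed over the edges $st$ with }(i,j)\in\square(s,t),
\end{equation}
so (a) holds. The space in (b) contains $Y_{a_s,b_s}$. By \eqref{eq blocks} and (L3), condition (b) thus says that $A_{ts}(\bar K_s)=0$ for all edges at $s$. The space in (c) is $\im\phi_{a_t-1,b_t-1}+\bar K_t$, which contains $Y_{a_t-1,b_t-1}\oplus\bar K_t$. In the same way, (c) says that $\im A_{ts}\subset\bar K_t$ for all edges at $t$. This proves the first claim. The second follows, since $G\times\pi^{-1}(\Sigma)\to Z$ is a base change of the smooth surjection $G\times\Sigma\to O$.
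\end{proof}

\para
For $\phi\in\pi(Z)$, let $U(\phi)$ be the set of vertices whose corner $(i,j)$ satisfies $\rank\phi_{ij}=\dim Y_{ij}$. It depends only on the orbit of $\phi$. For $\phi\in\pi(Z)\cap\Sigma$, by \eqref{eq blocks} and (L3), $U(\phi)$ is the set of vertices at which all incident $A_{ts}$ vanish. At any other vertex $s$, the subspace $\bar K_s$ is the kernel or the image of a non-zero incident map. Hence
\begin{equation}\label{eq fibre}
\pi^{-1}(\phi)\cong\PP_{U(\phi)} .
\end{equation}
By (P1), $\CF=\pi_*\underline F_Z$ is a parity complex on $O$. Its stalk at $\phi^0$ has total cohomology $H$.

\begin{prop}\
\label{prop sheaf}
\begin{enumerate}
\item The operators $h_s$ and $\vartheta_U$ on $H$ are induced by elements of $\End^\bullet(\CF)$.
\item If $\oeu_U=0$ for every non-empty $U\subset\Gamma$, then $\CF$ is indecomposable.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The class $h_s$ is the restriction of the first Chern class of an equivariant line bundle on $Z$. Let $Z^U\subset Z$ be the closed $G$-stable subvariety on which $U\subset U(\phi)$. It meets $\pi^{-1}(\Sigma)$ in the subbundle of $\CN$ given by the edges not meeting $U$. So $Z^U$ is smooth, and the Euler class of its normal bundle restricts to $\pm\eu_U$ on $\pi^{-1}(\phi^0)=\PP_\Gamma$.

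If $U\subset U(\phi)$, conditions (b) and (c) at the vertices of $U$ hold automatically. Forgetting $K_s$ for $s\in U$ therefore gives an equivariant map $Z^U\to Z'$ over $O$, which is a product of projective bundles with fibre $\PP_U$. Compose restriction from $Z$ to $Z^U$, integration along the fibres of $Z^U\to Z'$, pull-back to $Z^U$, and the Gysin map into $Z$. The resulting element of $\End^\bullet(\CF)$ acts on $H$ as $\pm\vartheta_U$.

(ii) The support $\pi(Z)$ is irreducible, and the generic fibre of $\pi$ is a point. If $\CF$ is decomposable, it thus has a non-zero summand $\CF'$ of smaller support. Choose an orbit $\CO$ which is open in the support of $\CF'$, and a point $\phi\in\CO\cap\Sigma$. Put $U=U(\phi)$. Let $N\subset O$ be a normal slice to $\CO$ at $\phi$, so small that $G\times N\to O$ is smooth and $N$ meets the support of $\CF'$ only in $\phi$. Then $\pi^{-1}(N)$ is smooth. By Lemma \ref{lem Euler}, the normal bundle $\nu$ of $\pi^{-1}(\phi)=\PP_U$ in $\pi^{-1}(N)$ has non-zero Euler class.

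The normal bundles of $\pi^{-1}(N)$ and of $\pi^{-1}(\Sigma)$ in $Z$ are trivial along this fibre. Comparing tangent bundles, we obtain
\[
c(\nu)=c(\CN|_{\PP_U})=\prod_{\text{edges $st$ meeting }U}(1-h_s-h_t),
\]
where $h_v=0$ for $v\notin U$. Let $m$ be the number of edges meeting $U$, and $m'$ the number of other edges. Every point $\phi'\in\CO\cap\Sigma$ has $U(\phi')=U$. So $\CO\cap\Sigma$ lies in the image of a vector bundle of rank $m'$ over $\PP_{\Gamma\setminus U}$. By transversality,
\begin{align*}
\rank\nu&=\dim Z-\dim\CO-\dim\PP_U\\
&=(\dim\PP_\Gamma+m+m')-\dim(\CO\cap\Sigma)-\dim\PP_U\ \geq\ m .
\end{align*}
Hence the Euler class of $\nu$ is $0$ or $\pm\oeu_U$, and the hypothesis forces $U=\emptyset$. But then the fibre is a point, and $\nu$ has positive rank because $\CO$ is not dense in $\pi(Z)$. Its Euler class is zero, a contradiction.
\end{proof}

\begin{thm}\label{thm realization}
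Suppose that $\oeu_U=0$ for every non-empty $U\subset\Gamma$, and let $\alpha$, $\Lambda$ be as in \eqref{eq alpha}. Then there is an idempotent $\ve\in R^\Lambda_\alpha$ such that $\ve R^\Lambda_\alpha\ve$ is a local algebra, and an action of this algebra on $H$ whose image contains all $h_s$ and all $\vartheta_U$.
\end{thm}

\begin{proof}
Let $M$ be the total cohomology of the stalk of $\CL$ at $\phi^0$. By Theorem \ref{thm Mak} (i), it is an $R_\alpha$-module, and $e(\bi)M$ is the cohomology of the variety of $\phi^0$-stable flags of type $\bi$. On this variety, the class $y_1$ is pulled back from the projective space of lines in $W_{i_1}$ (or of hyperplanes, depending on the convention for flags). So $y_1^{n_{i_1}}e(\bi)M=0$, and $M$ is an $R^\Lambda_\alpha$-module.

By Theorem \ref{thm Mak} (ii), $\CL$ has an indecomposable summand $\CE$ whose support is the closure of $\pi(Z)$. By Proposition \ref{prop sheaf} (ii) and (P2), $\CE|_O$ is a shift of $\CF$. Let $\ve\in R_\alpha$ be a projection onto $\CE$. Then $\ve M\cong H$. By (P3) and Proposition \ref{prop sheaf} (i), the operators $h_s$ and $\vartheta_U$ come from $\ve R_\alpha\ve$. Finally, $\ve R^\Lambda_\alpha\ve$ is a non-zero finite dimensional graded algebra, whose degree zero part is a quotient of the local algebra $\End(\CE)$. Such an algebra is local \cite{GG}.
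\end{proof}

\section{Loewy lengths of blocks and of Weyl modules}
\label{sec main}

\begin{prop}\label{prop KLR}
There is an absolute constant $C$ with the following property. For every $k\geq1$, there are $\ell\geq1$ and $n_1,\dots,n_\ell\geq0$ with $\ell+2+\sum n_i^2\leq Ck\log p$ such that
\[
\LL(R^\Lambda_\alpha)\geq2^k\qquad\text{for }\alpha=\sum n_i\alpha_i,\quad\Lambda=\sum n_i\Lambda_i ,
\]
where $R^\Lambda_\alpha$ is taken for the linear quiver.
\end{prop}

\begin{proof}
Take $\Gamma=\Gamma(p,k)$ with the layout of Corollary \ref{cor layout}. The left endpoints are distinct and $d_s\leq5$, so $n_i\leq5(C_0+1)$. Also $n_i=0$ for $i>C_0k\log p$. This gives the first inequality.

By Proposition \ref{prop counter} (i), Theorem \ref{thm realization} applies. So the operator $\theta$ is induced by an element of the local algebra $\ve R_\alpha^\Lambda\ve$. By Proposition \ref{prop counter} (ii), this element is not invertible, and hence lies in the radical, while its $(2^k-1)$-th power is non-zero. Now use \eqref{eq corner}.
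\end{proof}

The next lemma reduces the level to one. It is an instance of the uniqueness of minimal categorifications \cite{R}, and we include a direct proof.

\begin{lem}\label{lem level one}
Let $3\leq e<\infty$. Let $\alpha$ and $\Lambda=\sum l_i\Lambda_i$ be supported on $\{1,\dots,e-1\}$, with $R_\alpha^\Lambda\neq0$. Put $n=|\alpha|$ and $r=\sum l_i$. Then some $\He_m$ has a block $B$ of weight $(\Lambda,\alpha)-\frac12(\alpha,\alpha)$, with an idempotent $\ve$ which is a sum of $e(\bi)$'s, such that the following hold.
\begin{enumerate}
\item $\ve B\ve$ is a matrix algebra over $R^\Lambda_\alpha$.
\item Every dominance chain of partitions $\la$ with $\ve S^\la\neq0$ has at most $rn^2+1$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
On an abacus with runners $0,\dots,e-1$, take $r$ rows, of which $l_i$ have beads exactly on the runners $0,\dots,i-1$. Put the fuller rows first. This is the display of an $e$-core $\kappa$. Let $j$ be the number of beads modulo $e$, and take residues with respect to $\Lambda_j$. Then moving a bead forward onto runner $i$ adds a node of residue $i$. Let $\beta$ be the content of $\kappa$. The core $\kappa$ is the only partition of content $\beta$, and all its removable nodes have residue $0$. The algebra $R^{\Lambda_j}_\beta$ is a matrix algebra over $F$ of size $f=\dim S^\kappa$.

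Put $B=R^{\Lambda_j}_{\beta+\alpha}$. We have $(\Lambda_j-\beta,\alpha_i)=l_i$ for $i\neq0$, and $\kappa$ has weight $0$. So $B$ has the stated weight by \eqref{eq weight}. Let $\ve$ be the sum of the $e(\bi)$ whose first $|\beta|$ entries have content $\beta$.

Nodes of non-zero residue are added by moving beads within their rows. Thus the partitions $\la\supset\kappa$ for which $\la/\kappa$ has content $\alpha$ correspond to the $r$-partitions of content $\alpha$ for $\Lambda$, with one component for each row of the abacus. Standard tableaux of shape $\la/\kappa$ correspond to standard tableaux of the $r$-partition. By \eqref{eq dim},
\begin{equation}\label{eq count}
\dim\ve B\ve=f^2\dim R^\Lambda_\alpha .
\end{equation}
Only the last $n$ beads of each row can move. So these $\la$ agree with $\kappa$ outside a fixed set of at most $rn$ rows of the Young diagram. The sum, over these rows $a$, of $\sum_{b\leq a}(\la_b-\kappa_b)$ lies in $[0,rn^2]$ and strictly increases with dominance. This proves (ii).

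As a bimodule over $R_\beta\otimes R_\alpha$, the algebra $\ve B\ve$ is generated by the elements $\ve\psi_\sigma\ve$, with $\sigma$ a minimal double coset representative for $\FS_{|\beta|}\times\FS_n$. If $\sigma\neq1$, the strand in position $|\beta|$ ends among the last $n$ positions, so its residue is non-zero. As $\kappa$ has no removable node of such a residue, $\ve\psi_\sigma\ve=0$. Hence $\ve B\ve\cong R_\beta^{\Lambda_j}\otimes\bar R_\alpha$ for a graded quotient $\bar R_\alpha$ of $R_\alpha$.

The same argument and count apply with $\alpha_i$ $(i\neq0)$ in place of $\alpha$. They show that $\bar R_{\alpha_i}$ is a graded quotient of $F[y_1]$ of dimension $l_i$, so $y_1^{l_i}=0$ in it. This relation persists when further strands are added on the right. Thus $\bar R_\alpha$ is a quotient of $R^\Lambda_\alpha$, and they are equal by \eqref{eq count}. This proves (i).
\end{proof}

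\begin{lem}\label{lem cell}
Let $A$ be a cellular $F$-algebra with cell modules $S^\la$, and let $\ve$ be an idempotent fixed by the anti-involution. If every chain in $X=\{\la\mid\ve S^\la\neq0\}$ has at most $N$ elements, then
\[
\LL(\ve A\ve)\leq N\cdot\max_{\la\in X}\LL(S^\la).
\]
\end{lem}

\begin{proof}
Let $X_j$ be the set of $\la\in X$ such that every chain in $X$ with least element $\la$ has at most $j$ elements. Let $A^{\geq\la}$ and $A^{>\la}$ be the cell ideals, and put $P_j=\sum_{\la\in X_j}A^{\geq\la}\ve$. The module $A^{\geq\la}\ve/A^{>\la}\ve$ is a direct sum of copies of $S^\la$, and is zero for $\la\notin X$. Hence $P_N=A\ve$, and $A^{>\la}\ve\subset P_{j-1}$ for $\la\in X_j$. So each $P_j/P_{j-1}$ is a sum of quotients of modules $S^\la$ with $\la\in X$. This bounds $\LL(A\ve)$, and \eqref{eq corner} completes the proof.
\end{proof}

We can now prove the main result.

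\begin{thm}\label{thm main}
There is an absolute constant $c>0$ such that the following hold for every field $F$ of characteristic $p>0$ and every $q\in F^\times$.
\begin{enumerate}
\item Let $1\leq w<e<\infty$, and put $k=\lfloor cw/\log p\rfloor$. Then some $\He_m$ has a block $B$ of weight $w$, and a partition $\la$ in this block, with
\[
\LL(B)\geq2^k,\qquad\LL(W(\la))\geq\LL(S^\la)\geq\frac{2^k}{3w^3}.
\]
\item Let $q^2\neq1$ and $1\leq n<e\leq\infty$, and put $k=\lfloor cn/\log p\rfloor$. Then there are parameters $Q_1,\dots,Q_n\in q^{2\ZZ}$, and an $n$-partition $\la$ of $n$, with
\[
\LL(\He_{n,n})\geq2^k,\qquad\LL(W(\la))\geq\LL(S^\la)\geq\frac{2^k}{3n^3}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Put $c=1/C$, with $C$ as in Proposition \ref{prop KLR}. We may assume that $k\geq1$. Take $\ell$, $\alpha$, $\Lambda$ from that proposition. For $1\leq a\leq b$, put
\[
\alpha'=\alpha+a\alpha_{\ell+2},\qquad\Lambda'=\Lambda+b\Lambda_{\ell+2}.
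\]
In both cases $\ell+2<e$, so $\alpha'$ is supported on $\{1,\dots,e-1\}$. The vertex $\ell+2$ is not adjacent to the support of $\alpha$. Hence $R^{\Lambda'}_{\alpha'}$ is Morita equivalent to $R^\Lambda_\alpha\otimes R^{b\Lambda_{\ell+2}}_{a\alpha_{\ell+2}}$. The second factor is a non-zero cyclotomic nil-Hecke algebra, so $\LL(R^{\Lambda'}_{\alpha'})\geq2^k$.

(i) The weight $w_0$ of $R^\Lambda_\alpha$ satisfies $0\leq w_0\leq(\Lambda,\alpha)=\sum n_i^2<w$. Take $a=1$ and $b=w-w_0+1$. Then $R_{\alpha'}^{\Lambda'}$ has weight $w$, we have $|\alpha'|\leq w$, and $\Lambda'$ has level at most $2w$. Lemma \ref{lem level one} gives a block $B$ of weight $w$ with $\LL(B)\geq\LL(\ve B\ve)\geq2^k$. The remaining inequalities follow from Lemma \ref{lem cell} with $N=3w^3$, and from \eqref{eq Weyl}.

(ii) Take $a=b=n-|\alpha|$. Then $R^{\Lambda'}_{\alpha'}$ is a block of $\He_{n,n}$ for parameters in $q^{2\ZZ}$. Dominance on $n$-partitions of $n$ is defined by $n^2$ partial sums in $[0,n]$, so a chain has at most $n^3+1$ elements. Apply Lemma \ref{lem cell} with $\ve=1$, and \eqref{eq Weyl}.
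\end{proof}

\begin{cor}\
\label{cor Martin}
\begin{enumerate}
\item There is an absolute constant $C'$ such that, for every sufficiently large prime $p$ and every $w$ with $C'\log p\,\log\log p\leq w<p$, some $p$-block of weight $w$ of a symmetric group has an indecomposable projective module of Loewy length greater than $2w+1$. In particular, Martin's conjecture is false for all but finitely many primes.
\item There is no polynomial $f$ such that $\LL(B)\leq f(\LL(FD))$ for all primes $p$ and all $p$-blocks $B$ of finite groups with abelian defect group $D$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $q=1$, so that $e=p$ and $\He_m=F\FS_m$. Theorem \ref{thm main} (i) gives (0.1). For $C'$ large, $2^{\lfloor cw/\log p\rfloor}>2w+1$ in the stated range, which proves (i). For (ii), take $w=p-1$. Then $D=(\ZZ/p\ZZ)^{p-1}$ and $\LL(FD)=(p-1)^2+1$, whereas the right-hand side of (0.1) grows faster than every power of $p$.
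\end{proof}

\remarks
\label{rem final}

(i) In Theorem \ref{thm main} (ii) we have $e>n$, so the $q$-Schur algebras of degree at most $n$ are semisimple. By \cite[Lemma 2.2]{Wa}, $W(\la)$ is then a semisimple $U_q(\mathfrak g)$-module. Thus the restriction to $U_q(\mathfrak g)$, which determines the character of $W(\la)$, can split a radical series of exponential length.

(ii) We have $\dim\He_{n,n}=n^nn!$. So for fixed $p$, the exponent in Theorem \ref{thm main} (ii) is optimal up to a factor of order $\log n$.

(iii) The constant $c$ is effective but very small, and the proof does not locate the smallest counterexample to Martin's conjecture. It also needs $e$ to grow with $k$, so it does not determine the growth of $\LL(F\FS_m)$ for a fixed prime $p$.

\end{document}
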